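\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{torus_theorem}{Mapping Torus Surface Theorem~\ref{thm:main}}
\newtheorem*{random_corollary}{Corollary~\ref{cor:random}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\Z{\mathbb Z}
\newcommand\LL{\mathcal L}
\newcommand\PP{\mathcal P}
\newcommand\TT{\mathcal T}
\newcommand\Far{\textnormal{Far}}
\newcommand\cFar{\overline{\textnormal{Far}}}

\begin{document}

\title{Surface subgroups of hyperbolic mapping tori of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every hyperbolic ascending HNN extension of a nontrivial finitely generated free
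group contains a quasiconvex surface subgroup. This includes the mapping tori of all atoroidal
automorphisms, and so answers Gromov's surface subgroup question for hyperbolic free-by-cyclic
groups. Calegari and Walker found surface subgroups when the defining endomorphism is random.
Our proof combines ping-pong on the boundary of the free group, the topology of the
Cannon--Thurston map, and an explicit solution of a linear programming problem.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Gromov's surface subgroup question}

In this paper a {\em surface group} is the fundamental group of a closed orientable surface of
genus at least 2.

\begin{question}[Gromov]\label{question:Gromov}
Must a one-ended hyperbolic group have a surface subgroup?
\end{question}

Among the classes for which the answer is known to be yes are:
\begin{enumerate}
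\item closed hyperbolic 3-manifold groups (Kahn--Markovic \cite{KM});
\item doubles of free groups with $b_2>0$, and ascending HNN extensions of free groups by random
endomorphisms (Calegari--Walker \cite{CW});
\item random graphs of free groups (Calegari--Wilton \cite{CWi}) and random groups
(Calegari--Walker \cite{CW_random});
\item graphs of free groups with cyclic edge groups (Wilton \cite{W_pairs}).
\end{enumerate}

We study the {\em mapping torus}
$$F*_\phi:=\langle F,t \mid tgt^{-1}=\phi(g) \text{ for } g\in F\rangle$$
of an endomorphism $\phi$ of a finitely generated free group $F$. Sapir \cite[Problem~8.2]{Sapir}
asked which injective, non-surjective $\phi$ give groups with a surface subgroup. The Random
$f$-folded Surface Theorem of \cite{CW} provides one with probability $1-O(\exp(-n^c))$ when the
generators are sent to random reduced words of length $n$. Such endomorphisms are far from
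surjective. For automorphisms, the closest earlier result we know is due to Wilton
\cite{W_cubulated}: a hyperbolic free-by-cyclic group has a one-ended quasiconvex subgroup of
infinite index.

\subsection{Statement of results}

We answer Question~\ref{question:Gromov} for all mapping tori.

\begin{torus_theorem}
Let $\phi$ be an injective endomorphism of a nontrivial finitely generated free group $F$. If
$F*_\phi$ is hyperbolic, then it contains a quasiconvex surface subgroup.
\end{torus_theorem}

The endomorphism may be surjective, and it may be reducible. Mutanguha \cite{Mutanguha}, extending
Brinkmann \cite{Brinkmann}, proved that $F*_\phi$ is hyperbolic unless it contains a
Baumslag--Solitar group $BS(1,j)$ with $j\ge1$. So for {\em every} injective $\phi$, the group
$F*_\phi$ contains a surface group or some $BS(1,j)$. The second alternative is needed, as
$F\times\Z$ and $BS(1,2)$ show. We also recover the random theorem, with the correct order of
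decay.

\begin{random_corollary}
Fix $F$ of rank $k\ge2$, and let $\phi$ send the generators to independent, uniformly random
reduced words of length $n$. The probability that $F*_\phi$ has no surface subgroup is
$\exp(-\Theta(n))$.
\end{random_corollary}

We do not decide which non-hyperbolic mapping tori contain surface groups, and we do not settle
Question~\ref{question:Gromov} for general graphs of free groups.

\subsection{Method}

The essential case is that of a fully irreducible automorphism. Take a basis element $w$ and two
long words $u^+=\phi^n(w)$ and $u^-=\phi^{-m}(w)$, which are conjugate in $F*_\phi$. We find
subgroups of $F$ that are freely indecomposable relative to conjugates of powers of $u^\pm$, and
glue $u^+$ to $u^-$. The result is a one-ended graph of free groups with cyclic edge groups, and
Wilton's theorem \cite{W_pairs} finds a surface in it.

To make the gluing injective, it is enough that our subgroups avoid a bounded number of vertices,
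called {\em holes}, for each period of the axes of $u^\pm$ (\S\ref{sec:holes}). The holes play the
part of the conditions at $f$-vertices in \cite{CW}. In \S\ref{sec:cuts} we give a local criterion
for indecomposability in the presence of holes. This is in the spirit of the work of
Cashen--Macura \cite{CM} and Wilton \cite{W_one, W_cubulated} on cut sets. The two local conditions
define a linear programming problem, as in \cite{CW, W_pairs}. We solve it in \S\ref{sec:LP} by
adding a signed correction to Shearer's measure \cite{Shearer, Scott_Sokal}, which comes from the
theory of the Lov\'asz local lemma. No computer calculation is used. We assemble the subgroup in
\S\ref{sec:proof} and treat arbitrary endomorphisms in \S\ref{sec:general}.

\section{Laminations}\label{sec:laminations}

Until \S\ref{sec:general}, $F$ has rank $k$, and $\phi$ is an {\em automorphism} such that
$G:=F*_\phi$ is hyperbolic. We also assume $\phi$ is {\em fully irreducible}: no positive power
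carries a nontrivial proper free factor into a conjugate of itself. We may replace $\phi$ by a
power, since this replaces $G$ by a subgroup of finite index.

\subsection{Notation}

Fix a basis of $F$, with Cayley tree $T$, word length $|\cdot|$ and cyclic length $\|\cdot\|$. For
$X\subset T$, write $B_R(X)$ for the closed $R$-neighborhood and $\#X$ for the number of vertices.
A {\em line} is an unoriented bi-infinite geodesic, and an {\em axis} is a line with nontrivial
stabilizer in $F$. The group $G$ acts on $\partial T$, with $t$ acting by $\phi$, and therefore it
acts on lines.

If $X$ is a subtree and $h\notin X$ is a vertex, the {\em shadow} of $h$ from $X$ is the set of
ends whose ray from $X$ passes through $h$. A function from a subset of $\partial T$ to $\Z/2$
{\em splits} a line if it is defined at both ends of the line and takes different values there.

\subsection{Known results}

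Let $\Lambda^\pm$ be the attracting lamination of $\phi^{\pm1}$ \cite{BFH}. It is a closed
$G$-invariant set of lines containing no axis. A {\em leaf} is an element of
$\Lambda^+\cup\Lambda^-$, and a {\em leaf segment} is a finite segment of a leaf. We use the
following facts.

\begin{enumerate}
\item[(L1)] Let $w\ne1$. As $n\to\infty$ we have $\|\phi^{\pm n}(w)\|\to\infty$, and the counting
current of $\phi^{\pm n}(w)$, divided by this length, converges to a current $\mu^\pm$ with
support $\Lambda^\pm$. Here a {\em current} is a locally finite $F$-invariant measure on lines.
The convergence is due to Martin; see \cite{Uyanik}, and \cite{KL_laminations} for the support.

\item[(L2)] There is a continuous $G$-equivariant surjection $\pi:\partial T\to\partial G$, the
Cannon--Thurston map \cite{Mitra_CT}. Two distinct ends have the same image if and only if they
are joined by a finite chain of leaves, all in $\Lambda^+$ or all in $\Lambda^-$. Each fiber has at
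most $2k$ points, only countably many fibers have more than two, and an end of an axis is alone in
its fiber \cite[Theorems~1--3 and Proposition~4.5]{KL_fibers}.

\item[(L3)] The boundary $\partial G$ is the Menger curve \cite{KK, Brinkmann_splittings}. In
particular it stays connected when two points are removed.

\item[(L4)] After passing to a power, $\max(|\phi(g)|,|\phi^{-1}(g)|)\ge3|g|$ for all $g\in F$
\cite{Brinkmann}. We may also arrange that $|\phi^{\pm1}(g)|\ge2|g|-O(1)$ whenever $g$ labels a
segment of a leaf of $\Lambda^\pm$, because these leaves are legal for a train track
representative of $\phi^{\pm1}$.

\item[(L5)] Finitely generated subgroups of infinite index in $F$ are quasiconvex in $G$
(\cite[Theorem~3.4]{Mitra_SS}, with the correction in the appendix of \cite{KL_fibers}).
\end{enumerate}

An atom of a current is an axis, so $\mu^\pm$ have no atoms. Call a leaf {\em regular} if its two
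ends make up a whole fiber of $\pi$. By (L1) and (L2), every leaf segment lies in uncountably many
regular leaves. A regular leaf shares an end with no other line whose ends are identified by $\pi$.

\begin{lemma}\label{lem:pair}
Let $X\subset\partial T$ have at most two points. A continuous function $f:\partial T-X\to\Z/2$
that splits no leaf is constant.
\end{lemma}
\begin{proof}
The set $X'=\pi^{-1}\pi(X)$ is finite, and $\pi:\partial T-X'\to\partial G-\pi(X)$ is a quotient
map. By (L2), $f$ is constant on its fibers. By (L3), $f$ is therefore constant on the dense set
$\partial T-X'$.
\end{proof}

\section{Far sets and holes}\label{sec:holes}

\subsection{Bridges}

Let $A,A'\subset\partial T$ be closed sets with at least two points each. Their {\em bridge} is the
shortest segment between their convex hulls, and $\delta(A,A')$ is its length.

\begin{lemma}\label{lem:bridge}
There is an integer $d\ge1$ with the following property. If $\delta(A,A')\ge d$ and the bridge has
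label $g$, then
\begin{equation}\label{eq:bridge}
\delta(t^{\pm1}A,t^{\pm1}A')\ge|\phi^{\pm1}(g)|-d.
\end{equation}
Moreover, for some sign $\epsilon$ the sequence $\delta(t^{\epsilon j}A,t^{\epsilon j}A')$,
$j\ge0$, at least doubles at each step.
\end{lemma}
\begin{proof}
Every line from $A$ to $A'$ contains the bridge $[x,y]$. Since $\phi$ is a quasi-isometry, there is
a constant $d$ such that every line from $tA$ to $tA'$ passes within $d/2$ of $\phi(x)$ and of
$\phi(y)$. All these lines contain $[\phi(x),\phi(y)]$, apart from length $d/2$ at each end. A
segment common to all of them separates the two hulls. The same holds for $\phi^{-1}$, which proves
\eqref{eq:bridge}.

Put $\delta_j=\delta(t^jA,t^jA')$. By (L4) and \eqref{eq:bridge}, $\delta_j\ge d$ implies
$\max(\delta_{j-1},\delta_{j+1})\ge2\delta_j$. If $\delta_1\ge2\delta_0$, this forces
$\delta_2\ge2\delta_1$, and so on. The case $\delta_{-1}\ge2\delta_0$ is symmetric.
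\end{proof}

Fix a basis element $w$, with axis $\alpha$. The shadows from $\alpha$ of the vertices at distance
$d$ partition $\partial T-\partial\alpha$. They fall into finitely many $\langle w\rangle$-orbits;
let $c$ be the number of orbits. Apply Lemma~\ref{lem:bridge} to $\partial\alpha$ and one shadow
from each orbit, and give the whole orbit the resulting sign. Let $U^\pm$ be the union of the
shadows of sign $\pm$. These sets are open and $\langle w\rangle$-invariant, and
$$\partial T=U^+\sqcup\partial\alpha\sqcup U^-.$$

\subsection{The lines}

For each large $n$ choose $m=m(n)\to\infty$ so that $u^+:=\phi^n(w)$ and $u^-:=\phi^{-m}(w)$ have
cyclic lengths within a ratio independent of $n$. This is possible because $\phi^{-1}$ changes
lengths by a bounded factor. Put $\tau^+=t^n$ and $\tau^-=t^{-m}$. Let $\alpha^\pm=\tau^\pm\alpha$
be the axis of $u^\pm$, and let $\LL^\pm$ be its $F$-orbit. The orbits are different because $G$
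contains no $\Z^2$. Write $\LL=\LL_n=\LL^+\sqcup\LL^-$. Neither $u^\pm$ is a proper power, so each
vertex lies on exactly
$$N:=\|u^+\|+\|u^-\|$$
lines of $\LL$.

\begin{lemma}\label{lem:lines}
The families $\LL_n$ have the following properties.
\begin{enumerate}
\item For each leaf segment there is $\theta>0$ such that, for large $n$, the segment lies in at
least $\theta N$ lines of $\LL$.
\item For each $\epsilon>0$ there is $K$ such that, for large $n$, every segment of length $K$ lies
in at most $\epsilon N$ lines of $\LL$.
\item If $\ell_j\in\LL_{n_j}$ converge to a line $\ell$ and $n_j\to\infty$, then $\pi$ identifies
the ends of $\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
Statement (1) follows from (L1). So does (2), since $\mu^\pm$ have no atoms and the set of lines
through a vertex is compact. For (3), write $\ell_j=g_j\alpha$ with $g_j\in G$. The exponent of $t$
in $g_j$ tends to infinity in absolute value, so the uniform quasigeodesics $g_j\langle w\rangle$
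leave every bounded subset of $G$. The distance in $\partial G$ between their endpoints therefore
tends to zero, and $\pi$ is continuous.
\end{proof}

\begin{definition}
The {\em far set} of $\ell=g\alpha^\pm$, where $g\in F$, is $\Far(\ell):=g\tau^\pm U^\pm$. It is a
union of {\em tufts}, the images under $g\tau^\pm$ of the shadows making up $U^\pm$. Put
$\cFar(\ell):=\Far(\ell)\cup\partial\ell$.
\end{definition}

None of this depends on the choice of $g$. The set $\cFar(\ell)$ is closed, with complement
$g\tau^\pm U^\mp$. By Lemma~\ref{lem:bridge}, the bridge from $\partial\ell$ to a tuft has length
at least $2^{\min(m,n)}$.

\begin{definition}
Fix an integer $r\ge1$, to be specified in \S\ref{sec:LP}. For large $n$, each tuft of $\ell$ lies
in the shadow from $\ell$ of a single vertex at distance $r$ from $\ell$. These vertices are the
{\em holes} of $\ell$.
\end{definition}

The pairs consisting of a line and one of its holes form at most $c$ orbits under $F$. Hence:
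\begin{enumerate}
\item[(H1)] each vertex is a hole of at most $c$ lines;
\item[(H2)] a set of diameter less than $\min\|u^\pm\|$ contains at most $c$ holes of any one line.
\end{enumerate}
In particular, for large $n$ the set $\cFar(\ell)$ is not all of $\partial T$. So both $U^+$ and
$U^-$ are nonempty, and every line has holes.

\section{Cuts}\label{sec:cuts}

In this section we find a local condition on a family of lines which ensures that no continuous
function splits exactly one of them. Nothing here depends on $n$.

\subsection{Tests}

\begin{definition}
A {\em test} is a segment $I$ of positive length that is the intersection of two distinct regular
leaves. For each test choose two {\em pools} $\PP_1(I)$ and $\PP_2(I)$, each consisting of
$c\cdot\#I+1$ regular leaves, so that $\lambda_1\cap\lambda_2=I$ whenever $\lambda_i\in\PP_i(I)$.
Make these choices $F$-equivariantly, using no leaf twice. Let $Y(I)$ be the union of the pairwise
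intersections of distinct leaves of $\PP_1(I)\cup\PP_2(I)$.
\end{definition}

Such pools exist. If $I=\lambda\cap\lambda'$, there are uncountably many regular leaves through
each of $\lambda\cap B_1(I)$ and $\lambda'\cap B_1(I)$. There are only countably many tests, and
$F$ acts freely on tests and on leaves. The set $Y(I)$ is a finite tree containing $I$. Every leaf
segment lies in a test.

\begin{definition}
Given an integer $L$, a line $\ell$ {\em obstructs} a vertex $h$ if $h\in\ell$, or if
$\ell\cap B_L(h)$ is not contained in a leaf.
\end{definition}

\begin{proposition}\label{prop:cut}
There is an integer $L\ge1$ with the following property. Let $S$ be a set of lines and $O$ a set of
vertices such that
\begin{enumerate}
\item each ball of radius $L$ contains at most $c$ points of $O$;
\item no line of $S$ obstructs a point of $O$; and
\item each test $I$ of length at most $L$ with $Y(I)\cap O=\emptyset$ lies in a line of $S$.
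\end{enumerate}
Then no continuous function $\partial T\to\Z/2$ splits exactly one line of $S$.
\end{proposition}

\subsection{Limits of functions}\label{subsec:limits}

Given a root vertex $o$, call a vertex {\em mixed} for $f$ if $f$ is not constant on its shadow
from $o$. The shadow of $o$ itself is $\partial T$. A continuous $f$ has finitely many mixed
vertices.

Suppose we have continuous functions $f_j$ and roots $o_j$, and that for each $j$ the vertex $1$ is
a mixed vertex farthest from $o_j$. Pass to a subsequence so that $o_j$ is constant or converges to
an end $\xi$. If $x$ lies between $1$ and $o_j$, then on the shadow of $x$ the function $f_j$
depends only on the first $|x|+1$ steps of the ray from $x$. This leaves finitely many
possibilities. So after passing to a further subsequence there is a nonconstant continuous {\em
limit} $f$, defined on $\partial T$ or on $\partial T-\{\xi\}$. On each compact subset of its
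domain, $f$ agrees with $f_j$ for all large $j$.

\begin{lemma}\label{lem:extend}
Let $O$ be a finite set of vertices. Suppose $f:\partial T-\{\xi\}\to\Z/2$ is continuous and splits
no leaf disjoint from $O$. Then $f$ extends continuously to $\partial T$, and the extension splits
no leaf disjoint from $O$.
\end{lemma}
\begin{proof}
A {\em branch} is a component of the complement of an open edge, rooted at its endpoint on that
edge. We first claim there is a constant $R$ with this property: if a continuous function on the
ends of a branch splits no leaf in the branch, then all its mixed vertices are within $R$ of the
root. If not, take a sequence of counterexamples and translate a farthest mixed vertex to $1$. The
roots converge to an end, and the limit function splits no leaf. This contradicts
Lemma~\ref{lem:pair}.

Let $v_0,v_1,\dots$ be a ray to $\xi$, and let $A_j$ be the set of ends whose ray from $v_0$ leaves
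it at $v_j$. For large $j$ the branches hanging from the ray at $v_j$ miss $O$. So $f|A_j$ depends
only on the first $R+2$ steps from $v_j$. Suppose $f$ is nonconstant on $A_j\cup A_{j+1}$ for
infinitely many $j$. Translate these $v_j$ to $1$ and pass to a subsequence. The rays converge to a
line $\beta$, the translates of $O$ converge to an end of $\beta$, and the functions converge to a
nonconstant continuous function on $\partial T-\partial\beta$. That function splits no leaf, which
again contradicts Lemma~\ref{lem:pair}. Hence $f$ is constant near $\xi$, and it extends.

Finally, a leaf disjoint from $O$ is a limit of leaves that are disjoint from $O$ and do not end at
$\xi$. So the extension does not split it.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cut}]
Suppose there is a counterexample $(S_j,O_j,f_j)$ with $L=j$ for every $j$. Fix roots $o_j$. For
the given $S_j$, choose $f_j$ to have as few mixed vertices as possible. Translate so that $1$ is a
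farthest mixed vertex, and pass to a limit $f$. We may also assume that $O_j$ converges to a set
$O$, which has at most $c$ points by (1).

We show that $f$ splits no leaf $\lambda$ disjoint from $O$. Suppose it does. Choose a segment
$\gamma\subset\lambda$ so long that every line through $\gamma$ misses $O$ and, for all large $j$,
is split by $f_j$. Extend $\gamma$ to two tests $I$ and $I'$ that lie on no common line. The finite
trees $Y(I)$ and $Y(I')$ are covered by lines through $\gamma$. So they miss $O$, and they miss
$O_j$ for large $j$. By (3), two different lines of $S_j$ contain $\gamma$. Both are split by
$f_j$, a contradiction.

By Lemma~\ref{lem:extend} we may regard $f$ as a continuous function on $\partial T$ that splits no
leaf disjoint from $O$. It is not constant, so by Lemma~\ref{lem:pair} there is a point $h\in O$.
Choose $R$ so that $O\subset B_R(h)$ and $f$ is constant on the ends of each component of
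$T-B_R(h)$. Let $j$ be large. By (2), a line of $S_j$ either misses $B_R(h)$, or agrees in
$B_{R+1}(h)$ with a leaf disjoint from $O$. In neither case is it split by $f$. So $f_j+f$ splits
exactly one line of $S_j$.

If the roots $o_j$ are constant, then $f_j+f=0$ for large $j$, which is absurd. Otherwise choose
$x\in[1,\xi)$ so that $f$ is constant outside the shadow of $x$. For large $j$ we have $f_j=f$ on
that shadow. Then every mixed vertex of $f_j+f$ is mixed for $f_j$, and $1$ is no longer mixed.
This contradicts the choice of $f_j$.
\end{proof}

\section{Linear programming}\label{sec:LP}

Fix $L$ as in Proposition~\ref{prop:cut}, and define holes using $r:=L+1$. From now on {\em all
tests have length at most $L$}, so there are finitely many orbits of tests. Let $q$ be the number
of tests through a vertex. Each constant below depends only on those chosen before it, and $n$ is
chosen last.

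\subsection{Conflicts}

\begin{lemma}\label{lem:regular}
For each $R$ there is $K(R)\ge R$ such that the following holds for large $n$. If $\lambda$ is in a
pool of $I$, and $\ell\in\LL$ meets $B_R(I)$ but does not contain $I$, then
$\ell\cap\lambda\subset B_{K(R)}(I)$.
\end{lemma}
\begin{proof}
Otherwise, for some fixed $I$ and $\lambda$, there are lines $\ell_j\in\LL_{n_j}$ with
$n_j\to\infty$ that do not contain $I$ and converge to a line sharing an end with $\lambda$. By
Lemma~\ref{lem:lines}(3) and regularity, the limit is $\lambda$. So $\ell_j\supset I$ for large
$j$, a contradiction.
\end{proof}

Choose an integer $D\ge K(0)+r$ that bounds the diameters of all the $Y(I)$. Put $\Delta:=2D+r$.

\begin{definition}
The {\em halo} of $\ell\in\LL$ is the $D$-neighborhood of its set of holes. The {\em support} of
$\ell$ is the union of $\ell$ and its halo, which is a subtree. For $X\subset T$, let $\LL[X]$ be
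the set of lines whose supports meet $X$.

Two distinct lines {\em conflict} if their halos meet, or if one obstructs a hole of the other. A
subset of $\LL$ is {\em compatible} if no two of its lines conflict. A test $I$ {\em fails} for
$S\subset\LL$ if no line of $S$ contains $I$ and no line of $S$ has a hole in $Y(I)$.
\end{definition}

If two lines conflict, then their supports meet, and one of them has a hole within $\Delta$ of both
lines. For any vertex $v\in I$, whether $I$ fails for $S$ depends only on $S\cap\LL[v]$.

Let $S$ be compatible with no failing test, and let $O$ be the set of holes of its lines. Then $S$
and $O$ satisfy the hypotheses of Proposition~\ref{prop:cut}. Indeed, a ball of radius $L$ contains
holes of at most one line, so (H2) gives (1). No line obstructs its own holes, since $r>L$, and
this gives (2). Our aim is to construct such sets periodically and evenly.

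\begin{proposition}\label{prop:periodic}
For large $n$ there are a finite nonempty right $F$-set $\Omega$, a number $p>0$, and sets
$S_\omega\subset\LL$ for $\omega\in\Omega$, such that
\begin{enumerate}
\item $S_{\omega g}=g^{-1}S_\omega$ for $g\in F$;
\item each $S_\omega$ is compatible and has no failing test; and
\item each line of $\LL$ belongs to $S_\omega$ for exactly $p|\Omega|$ values of $\omega$.
\end{enumerate}
\end{proposition}

\subsection{Room for repairs}

We will repeatedly use a fact about trees.
\begin{enumerate}
\item[$(*)$] If two lines meet a subtree $X$ and their intersection lies in $X$, then every point
within $s$ of both lines lies in $B_s(X)$.
\end{enumerate}
For otherwise both lines would contain the segment joining $X$ to a ball disjoint from $X$.

Put $K_1:=K(D+r)$. Choose $K_2>K_1+\Delta$ so large that
$$B_{\Delta+1}(\lambda\cap\lambda')\subset B_{K_2}(I)\cap B_{K_2}(I')$$
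whenever $\lambda\ne\lambda'$ belong to pools of tests $I$ and $I'$ (possibly equal) with a common
vertex. For $\lambda$ in a pool of $I$, let $E(\lambda)$ be the set of lines of $\LL$ that agree
with $\lambda$ in $B_{K_2}(I)$ and have no hole there.

\begin{lemma}\label{lem:room}
There is $\theta>0$ such that the following hold for large $n$.
\begin{enumerate}
\item Each $E(\lambda)$ has at least $\theta N$ elements.
\item Suppose $\lambda\ne\lambda'$ belong to pools of tests with a common vertex. Then any
$a\in E(\lambda)$ and $a'\in E(\lambda')$ are distinct and do not conflict.
\item Suppose $S\subset\LL[I]$ is compatible and $I$ fails for $S$. Then each pool of $I$ contains
a leaf $\lambda$ such that no line of $E(\lambda)$ conflicts with a line of $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
Statement (1) follows from Lemma~\ref{lem:lines}(1) and (H1). In (2) we have
$a\cap a'=\lambda\cap\lambda'$. Neither line has a hole within $\Delta$ of this set, so $(*)$ rules
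out a conflict.

For (3), let $\lambda$ be in the pool, and suppose $a\in E(\lambda)$ conflicts with $\ell\in S$.
The line $\ell$ meets $B_{D+r}(I)$ and does not contain $I$. So $\ell\cap a\subset B_{K_1}(I)$ by
Lemma~\ref{lem:regular}. By $(*)$, no hole of $a$ is within $\Delta$ of both lines. Thus the
conflict must be that $a$ obstructs a hole $h$ of $\ell$. Now $h$ is within $r$ of both lines, so
$h\in B_{K_1+r}(I)$. Hence $a$ agrees with the leaf $\lambda$ in $B_L(h)$, and therefore
$h\in\lambda$.

If $\ell$ meets $I$, the same argument with $K(0)$ in place of $K_1$ shows that $h\in B_D(I)$. So
in every case the halo of $\ell$ meets $I$. Halos of lines of $S$ are disjoint, so this leaves at
most $\#I$ possibilities for $\ell$. By (H2) it leaves at most $c\cdot\#I$ possibilities for $h$.
None of these lies in $Y(I)$, because $I$ fails. So each lies on at most one leaf of the pool, and
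some leaf of the pool avoids them all.
\end{proof}

\subsection{Shearer's measure}

Fix an integer $M>2^q/\theta$, and put $p:=M/N$. Introduce a variable $x_\ell$ for each line, and
write $x^S=\prod_{\ell\in S}x_\ell$. We identify a signed measure on the subsets of a finite set of
lines with its generating polynomial. For a set $X$ of lines, let $|_X$ denote the substitution
$x_\ell=1$ for all $\ell\notin X$. This takes the marginal on $X$.

For finite $X\subset\LL$, define
$$\Sigma_X:=\sum_{S\subset X\text{ compatible}}p^{|S|}\prod_{\ell\in S}(x_\ell-1)
=:\sum_{S\subset X}\sigma_X(S)\,x^S.$$
Then $\sigma_X$ has total mass 1, it vanishes on incompatible sets, and
$\Sigma_X|_{X'}=\Sigma_{X'}$ for $X'\subset X$. Its positivity is proved by the usual local lemma
induction \cite{Shearer, Scott_Sokal}.

\begin{lemma}\label{lem:Shearer}
Let $n$ be large, let $W=B_L(v)$ for a vertex $v$, and let $X\subset\LL[W]$. If $S\sqcup J\subset X$
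is compatible, then $\sigma_X(S\sqcup J)\ge p^{|J|}\sigma_X(S)>0$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:lines}(2), choose $K_3$ so that each segment of length $K_3$ lies in at most
$N/(16M)$ lines. Call a line of $X$ {\em special} if it has a hole in $B_{K_3+\Delta}(W)$, and
{\em ordinary} otherwise. By (H1) the number of special lines is bounded independently of $n$.
Ordinary lines meet $W$, so there are at most $N\cdot\#W$ of them.

Two ordinary lines in conflict both meet $W$ and a common ball at distance more than $K_3$ from
$W$. So they leave $W$ along a common segment of length $K_3$. Hence an ordinary line conflicts
with at most $N/(8M)$ ordinary lines.

Put $y_\ell=2p$ if $\ell$ is ordinary, and $y_\ell=2p\exp(2M\cdot\#W)$ if $\ell$ is special. Let
$\Gamma(\ell)$ be the set of lines of $X$ in conflict with $\ell$. As $n\to\infty$, the product of
$1-y_{\ell'}$ over $\Gamma(\ell)$ is at least $3/4-o(1)$ for ordinary $\ell$, and at least
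$\exp(-2M\cdot\#W)-o(1)$ for special $\ell$. So for large $n$ we have $y_\ell<1$ and
\begin{equation}\label{eq:LLL}
p\le y_\ell\prod_{\ell'\in\Gamma(\ell)}(1-y_{\ell'}).
\end{equation}

For $A\subset X$, let $Z(A)$ be the sum of $(-p)^{|S|}$ over compatible $S\subset A$. For
$\ell\in A$,
$$Z(A)=Z(A-\ell)-p\,Z(A-\ell-\Gamma(\ell)).$$
Induction on $|A|$, using \eqref{eq:LLL}, gives $0<(1-y_\ell)Z(A-\ell)\le Z(A)\le Z(A-\ell)$. Thus
$Z$ is positive and decreasing. For compatible $S$ we have
$\sigma_X(S)=p^{|S|}Z(X-S-\bigcup_{\ell\in S}\Gamma(\ell))$, and the lemma follows.
\end{proof}

\subsection{Solving the matching equations}

A {\em state} at a vertex $v$ is a compatible subset of $\LL[v]$ for which no test through $v$
fails. Our linear programming problem asks for an equivariant family of probability measures $Q_v$
on states, satisfying the {\em matching equations}: for adjacent $v$ and $v'$, the marginals of
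$Q_v$ and $Q_{v'}$ on $\LL[v]\cap\LL[v']$ agree. Shearer's measures satisfy these equations, but
they allow tests to fail. We repair each failure in a way that cannot be seen from outside the
test.

Let $S$ be compatible. If $I$ does not fail for $S$, put $R_I(S):=1$. If it does, apply
Lemma~\ref{lem:room}(3) to $S\cap\LL[I]$ to choose $\lambda_1\in\PP_1(I)$ and
$\lambda_2\in\PP_2(I)$. Make this choice equivariantly, and as a function of $I$ and $S\cap\LL[I]$
only. Let $\bar x_i$ be the average of $x_a$ over $a\in E(\lambda_i)$, and put
$$R_I(S):=\bar x_1+\bar x_2-\bar x_1\bar x_2=1-(1-\bar x_1)(1-\bar x_2).$$
Now define
\begin{equation}\label{eq:Q}
Q_v:=\Bigl(\sum_S\sigma_{\LL[B_L(v)]}(S)\,x^S\prod_{I\ni v}R_I(S)\Bigr)\Big|_{\LL[v]}.
\end{equation}

\begin{lemma}\label{lem:solution}
The $Q_v$ are rational probability measures on states, and they satisfy the matching equations.
Each line of $\LL[v]$ is present with probability $p$.
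\end{lemma}
\begin{proof}
Set all variables but one, say $x_\ell$, equal to 1. Every $R_I(S)$ becomes 1, because
$E(\lambda_1)$ and $E(\lambda_2)$ are disjoint. So $Q_v$ becomes $1+p(x_\ell-1)$. This gives the
total mass and the last statement.

Next let $e=[v,v']$ be an edge. The set $X=\LL[v]\cap\LL[v']$ consists of the lines whose supports
contain $e$. Suppose a failing test $I$ contains $v$ but not $e$. Since
$\lambda_1\cap\lambda_2=I$, some $\lambda_i$ does not contain $e$. The lines of $E(\lambda_i)$ have
no holes within $K_2>D+1$ of $I$, so none of them is in $X$. Hence $R_I(S)|_X=1$. The tests that
contain $e$ lie in $W=B_L(v)\cap B_L(v')$, and so
$$Q_v|_X=\Bigl(\sum_S\sigma_{\LL[W]}(S)\,x^S\prod_{I\supset e}R_I(S)\Bigr)\Big|_X.$$
This is symmetric in $v$ and $v'$, which proves the matching equations.

It remains to show that $Q_v$ is supported on states and is nonnegative. Expand the product in
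\eqref{eq:Q} for a fixed $S$. Each term is a multiple of $x^J$, where $J$ has one or two lines from
the sets $E(\lambda_i)$ for each failing test through $v$. By Lemma~\ref{lem:room}(1) and (2),
these lines are distinct, each $J$ arises once, and the coefficient has absolute value at most
$(\theta N)^{-|J|}$. The lines of $J$ pass through $v$ and are not in $S$. By
Lemma~\ref{lem:room}(2) and (3), the set $(S\cap\LL[v])\sqcup J$ is compatible, and by construction
no test through $v$ fails for it. So it is a state.

Now fix a state $S'$, and write $\sigma=\sigma_{\LL[v]}$. The terms with $J=\emptyset$ contribute
exactly $\sigma(S')$ to the coefficient of $x^{S'}$. In any other contributing term, $J$ is the set
of lines of $S'$ that contain a test through $v$ failing for $S'-J$. Thus $J$ is determined by a
subset of the $q$ tests through $v$, and there are at most $2^q$ possibilities for it. By
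Lemma~\ref{lem:Shearer}, each contributes at most
$$\sigma(S'-J)\,(\theta N)^{-|J|}\le(\theta M)^{-|J|}\,\sigma(S')<2^{-q}\,\sigma(S')$$
in absolute value. So the coefficient is positive.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:periodic}]
Clear denominators. This gives a finite set $\Omega$ and states $s(\omega)$ at the vertex $1$, in
which each state occurs with the frequency prescribed by $Q_1$. For each basis element $z$, the
matching equations give a permutation $\omega\mapsto\omega z$ of $\Omega$ with
$$s(\omega)\cap\LL[z]=z\,s(\omega z)\cap\LL[1].$$
These permutations define a right action of $F$. Put $S_\omega:=\bigcup_{g\in F}g\,s(\omega g)$, so
that (1) holds. Supports are connected, so $S_\omega\cap\LL[g]=g\,s(\omega g)$ for every vertex
$g$. Every conflict and every failing test can be seen at a single vertex, so (2) holds. The last
statement of Lemma~\ref{lem:solution} gives (3).
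\end{proof}

\section{Fully irreducible automorphisms}\label{sec:proof}

\begin{theorem}\label{thm:iwip}
If $\phi$ is a fully irreducible automorphism and $G=F*_\phi$ is hyperbolic, then $G$ contains a
quasiconvex surface subgroup.
\end{theorem}

We use two theorems of Wilton about the fundamental group $P$ of a finite graph of finitely
generated nonabelian free groups with infinite cyclic edge groups.
\begin{enumerate}
\item[(W1)] If each vertex group is freely indecomposable relative to its incident edge groups,
then $P$ is one-ended \cite[Theorem~18]{W_one}.
\item[(W2)] If $P$ is one-ended and hyperbolic, then it contains a quasiconvex surface subgroup
\cite[Theorem~A]{W_pairs}.
\end{enumerate}
So it suffices to find a quasiconvex subgroup of $G$ of the kind described in (W1). Fix a large
$n$, and take $\Omega$ and $S_\omega$ from Proposition~\ref{prop:periodic}.

\subsection{The graph of groups}

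Let $F_1$ be a characteristic subgroup of finite index in $F$ that acts trivially on $\Omega$. It
preserves each $S_\omega$. Since $u^+=\phi^{n+m}(u^-)$, the elements $u^\pm$ have the same order
$\nu$ in $F/F_1$. So $\LL^+$ and $\LL^-$ each consist of $[F:F_1]/\nu$ orbits under $F_1$. By
Proposition~\ref{prop:periodic}(3), the number of pairs
\begin{equation}\label{eq:pairs}
(\omega,\ F_1\text{-orbit of lines in }S_\omega\cap\LL^\pm)
\end{equation}
is positive, and is the same for both signs.

For each $\omega$, delete from $T$ the holes of the lines of $S_\omega$, together with the open
edges at them. Every line of $S_\omega$ lies in a component of what remains. Choose one component
$T'$ from each $F_1$-orbit of components that contain such a line. Its stabilizer $H$ in $F_1$ acts
cocompactly on $T'$, and has infinite index in $F$.

Take the Grushko decomposition of $H$ relative to the stabilizers of the lines of $S_\omega$ in
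$T'$. Each $H$-orbit of these lines has a representative whose stabilizer lies in one of the
relatively indecomposable factors. Choose such representatives, and call them {\em marked lines}.
Call the factors that have marked lines {\em pieces}. A piece is freely indecomposable relative to
the stabilizers of its marked lines. The marked lines of all the pieces, over all $\omega$,
correspond bijectively to the pairs \eqref{eq:pairs}.

\begin{lemma}
No piece is cyclic.
\end{lemma}
\begin{proof}
A cyclic piece $\langle z\rangle$ is the stabilizer of its only marked line $\ell$. Then
$H=\langle z\rangle*H'$, and the stabilizers of the lines outside the orbit of $\ell$ are conjugate
into $H'$. In the Cayley tree of $H$ for a basis made of $z$ and a basis of $H'$, the edge $[1,z]$
lies on the axis of $z$ and on the axis of no other line stabilizer. So some continuous function on
$\partial H=\partial T'$ splits $\ell$ and no other line of $S_\omega$ in $T'$.

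Extend this function to the vertices of $T'$ so that it changes value across finitely many edges.
Then extend it to $\partial T$ using nearest point projection to $T'$. The remaining lines of
$S_\omega$ are disjoint from $T'$, so they are not split. This contradicts
Proposition~\ref{prop:cut}.
\end{proof}

Match the marked lines in $\LL^+$ bijectively with those in $\LL^-$. For a matched pair
$\ell=g\alpha^+$ and $\ell'=g'\alpha^-$, put $s:=g\,t^{n+m}g'^{-1}$. The stabilizers of $\ell$ and
$\ell'$ in their pieces are generated by $g(u^+)^\nu g^{-1}$ and $g'(u^-)^\nu g'^{-1}$, and $s$
conjugates the second generator to the first. Furthermore
\begin{equation}\label{eq:swap}
s\,\partial\ell'=\partial\ell,\qquad s\,\Far(\ell')=g\tau^+U^-=\partial T-\cFar(\ell).
\end{equation}
We obtain a finite graph of groups, with a vertex for each piece and an edge for each matched pair.
Let $P$ be the fundamental group of one component. It is one-ended by (W1). The inclusions of the
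pieces and the elements $s$ define a homomorphism $\rho:P\to G$.

\subsection{Injectivity}

Let $\TT$ be the Bass--Serre tree of $P$. A vertex $y$ of $\TT$ is represented by a path in the
graph of groups ending at a piece $V$. The image $g_y\in G$ of this path is well defined up to
right multiplication by $V$, and $\rho$ maps the stabilizer of $y$ isomorphically to
$g_yVg_y^{-1}$. The oriented edges $e$ leaving $y$ correspond bijectively to the $V$-translates
$\ell$ of the marked lines of $V$. Define
$$\partial y:=g_y\partial V,\quad \partial e:=g_y\partial\ell,\quad \Far(e):=g_y\Far(\ell),\quad
\cFar(e):=g_y\cFar(\ell).$$
These assignments are $\rho$-equivariant. If $\bar e$ denotes the reverse of $e$, then
\eqref{eq:swap} gives
\begin{equation}\label{eq:sides}
\partial T=\Far(e)\sqcup\partial e\sqcup\Far(\bar e).
\end{equation}

\begin{lemma}\label{lem:disjoint}
The sets $\cFar(e)$, for the edges $e$ leaving a vertex $y$, are pairwise disjoint. The sets
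$\Far(e)$ are disjoint from $\partial y$.
\end{lemma}
\begin{proof}
After applying $g_y^{-1}$, we are considering lines of some $S_\omega$ in one component $T'$. Let
$h$ be a hole of such a line $\ell$. The segment from $\ell$ to $h$ lies in the halo of $\ell$, so
it contains no hole of another line of $S_\omega$. It contains no other hole of $\ell$ either,
since these all have distance $r$ from $\ell$. So the shadow of $h$ consists of ends whose rays
from $T'$ leave $T'$ at $h$.

Distinct lines of $S_\omega$ have distinct holes. Their far sets are therefore disjoint from each
other and from $\partial T'$. Finally, $\partial T'$ contains $\partial V$ and each $\partial\ell$,
and distinct axes have no common end.
\end{proof}

\begin{proposition}
The homomorphism $\rho$ is injective.
\end{proposition}
\begin{proof}
If $e,e'$ are consecutive edges of a geodesic in $\TT$, then Lemma~\ref{lem:disjoint} and
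\eqref{eq:sides} give $\cFar(e')\subset\Far(e)$. So an element that translates an edge $e$ forward
along its axis in $\TT$ maps $\cFar(e)$ to a proper subset of itself, and is not in the kernel.
Every other element lies in a vertex stabilizer, on which $\rho$ is injective.
\end{proof}

\subsection{Quasiconvexity}

Identify $P$ with its image. Let $\Xi\subset\partial T$ be the closure of $\bigcup_y\partial y$.
For each vertex $y$,
\begin{equation}\label{eq:Xi}
\Xi\subset\partial y\cup\bigcup_{e\text{ leaving }y}\Far(e).
\end{equation}
Indeed, the right side contains every $\partial y'$, by the nesting just proved. It is also closed.
To see this, apply $g_y^{-1}$ and note that the holes in question are within $r$ of the minimal
subtree of $V$. So points in the shadows of distinct holes can accumulate only on $\partial V$.

\begin{lemma}\label{lem:separate}
If $n$ is large, then $\pi(\Xi\cap\Far(e))$ and $\pi(\Xi\cap\cFar(\bar e))$ are disjoint for every
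$e$.
\end{lemma}
\begin{proof}
Points of $\partial e$ are alone in their fibers. So suppose that $\xi\in\Xi\cap\Far(e)$ and
$\eta\in\Xi\cap\Far(\bar e)$ have the same image. By (L2) they are joined by a chain of at most
$2k$ leaves. We assume these are in $\Lambda^-$; the other case is symmetric. Reversing $e$ and
exchanging $\xi$ with $\eta$ if necessary, we may assume that at its initial vertex $y$ the edge
$e$ corresponds to a line $\ell\in\LL^+$. Apply $g_y^{-1}$.

Now $\xi$ lies in a tuft $A$ of $\ell$. By \eqref{eq:Xi} and the proof of
Lemma~\ref{lem:disjoint}, $\eta$ is outside the shadow of the corresponding hole. So the line from
$\eta$ to $\xi$ contains all but the first $r$ edges of the bridge from $\partial\ell$ to $A$. Let
$g$ be the label of this bridge, so that $|g|\ge2^n$.

The line from $\eta$ to $\xi$ is covered by the leaves of the chain. Hence $g$ is a reduced product
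of a word of length $r$ and at most $2k$ labels of segments of leaves of $\Lambda^-$. By (L4) and
bounded cancellation, $|\phi^{-1}(g)|\ge2|g|-O(1)$, with a constant independent of $n$. On the
other hand, \eqref{eq:bridge} and the definition of $U^+$ give
$$|\phi^{-1}(g)|\le\delta(t^{-1}\partial\ell,t^{-1}A)+d\le|g|/2+d.$$
For large $n$ these inequalities contradict each other.
\end{proof}

\begin{proposition}
The subgroup $P$ is quasiconvex in $G$.
\end{proposition}
\begin{proof}
A subgroup of a hyperbolic group is quasiconvex if and only if all its limit points are conical
\cite{Swenson}. Recall that $a\in\partial G$ is {\em conical} for $P$ if there are $p_j\in P$ and
points $b\ne b'$ such that $p_ja\to b'$, and $p_ja'\to b$ for all $a'\ne a$. The set $\pi(\Xi)$ is
nonempty, closed and $P$-invariant, so it contains the limit set of $P$.

Let $\zeta\in\Xi$. If $\zeta\in\partial y$ for some $y$, then $\pi(\zeta)$ is a limit point of the
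stabilizer of $y$. That subgroup is quasiconvex by (L5), so $\pi(\zeta)$ is conical.

Otherwise \eqref{eq:Xi} and \eqref{eq:sides} give a geodesic ray $e_1,e_2,\dots$ in $\TT$ with
$\zeta\in\Far(e_j)$ for all $j$. Along a subsequence there are $p_j\in P$ taking $e_j$ to one fixed
edge $e$. The stabilizer of $e$ acts cocompactly on $\Far(e)$, so we may arrange that $p_j\zeta$
converges to a point of $\Xi\cap\Far(e)$. Let $b'$ be the image of this point under $\pi$.

The $p_j$ are distinct. So along a further subsequence there are $a,b\in\partial G$ such that
$p_ja'\to b$ for all $a'\ne a$. One of the two points of $\pi(\partial e_1)$ differs from $a$, and
$p_j\partial e_1\subset\Xi\cap\cFar(\bar e)$. Hence $b\in\pi(\Xi\cap\cFar(\bar e))$, and
$b\ne b'$ by Lemma~\ref{lem:separate}. It follows that $a=\pi(\zeta)$, and this point is conical.
\end{proof}

Thus $P$ is one-ended and hyperbolic. By (W2) it contains a quasiconvex surface subgroup, which is
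then quasiconvex in $G$. This proves Theorem~\ref{thm:iwip}.

\section{Arbitrary endomorphisms}\label{sec:general}

\subsection{Invariant free factors}

Now let $\phi$ be any injective endomorphism of $F$, and let $G=F*_\phi$. The following lemma is
proved by the familiar method of coarse retraction in a tree of spaces.

\begin{lemma}\label{lem:undistorted}
If $A$ is a nontrivial free factor with $\phi(A)\le A$, then $H=\langle A,t\rangle\cong
A*_{\phi|A}$ is undistorted in $G$.
\end{lemma}
\begin{proof}
Every element of a mapping torus has the form $t^{-i'}gt^i$ with $g$ in the base group and
$i,i'\ge0$. This gives the isomorphism. The groups $\phi^{-i}(A)$ form an increasing chain of free
factors contained in $H$. The chain stabilizes, so we may assume $\phi^{-1}(A)=A$.

For each $i$, the nontrivial groups $\phi^{-i}(g^{-1}Ag)$ with $g\in F$ form a free factor system,
by Kurosh's theorem. These systems increase with $i$, so they stabilize too. For
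$x=t^{-i'}gt^i\in G$, put
$$A_x:=F\cap x^{-1}Hx=\phi^{-i}(g^{-1}Ag).$$
We have shown that these groups fall into finitely many conjugacy classes in $F$. The group
$\bigcup_it^{-i}At^i$ is normalized by $t$ and is malnormal in $\bigcup_it^{-i}Ft^i$. So
$A_x=A_y\ne1$ implies $Hx=Hy$.

When $A_x\ne1$, let $z_x\in F$ be the vertex nearest to $1$ in the minimal subtree of $A_x$, and
put $\kappa(x):=xz_x$. The minimal subtree of $A_{\kappa(x)}$ contains $1$, so only finitely many
such subgroups occur. Hence $\kappa(x)$ is within bounded distance of $H$. For $x\in H$ we have
$\kappa(x)=xz_1$. Multiplying $x$ on the right by a basis element moves $\kappa(x)$ by at most 1.

It remains to consider the edges $[x,xt]$ of the Cayley graph. Note that $A_{xt}=\phi^{-1}(A_x)$.
Suppose $A_x\ne1$, and project $\phi(F)$ to the minimal subtree of $A_x$. Fiber products of finite
Stallings graphs are finite, so one of the following holds, with bounds independent of $x$.
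\begin{enumerate}
\item We have $A_{xt}\ne1$, and the projection is within bounded distance of the minimal subtree of
$\phi(F)\cap A_x=\phi(A_{xt})$. Since $\phi$ is a quasi-isometric embedding, $z_x$ is then within
bounded distance of $\phi(z_{xt})$. So $\kappa(xt)=x\phi(z_{xt})t$ is within bounded distance of
$\kappa(x)$.
\item We have $A_{xt}=1$, and the projection has bounded diameter. The edges from $x\phi(F)$ to
$xtF$ cut off a part of the Cayley graph on which every $A_y$ is trivial, and $\kappa(x\phi(F))$
has bounded diameter. Extend $\kappa$ over this part by a constant value in $\kappa(x\phi(F))$.
\end{enumerate}
This defines $\kappa$ on all of $G$, because $A_{yt^{-j}}\ne1$ for any $y$ and large $j$. Up to
bounded error, $\kappa$ is a Lipschitz retraction onto $H$. So $H$ is undistorted.
\end{proof}

\begin{theorem}[Mapping Torus Surface Theorem]\label{thm:main}
Let $\phi$ be an injective endomorphism of a nontrivial finitely generated free group $F$. If
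$F*_\phi$ is hyperbolic, then it contains a quasiconvex surface subgroup.
\end{theorem}
\begin{proof}
Among the nontrivial free factors that some positive power of $\phi$ carries into a conjugate of
themselves, choose $A$ of least rank. Pass to a finite index subgroup $\langle F,gt^j\rangle$ so
that $\phi(A)\le A$. The restriction $\psi=\phi|A$ is fully irreducible, by minimality. By
Lemma~\ref{lem:undistorted}, $H=A*_\psi$ is quasiconvex, and hence hyperbolic. In particular $A$ is
not cyclic.

If $\phi$ is an automorphism, then $\psi(A)$ is a free factor of $A$ of full rank. So $\psi$ is an
automorphism, and Theorem~\ref{thm:iwip} applies to $H$. This proves the theorem for all
automorphisms.

In general, a standard chain of results shows that $H$ is virtually the mapping torus of an
automorphism. A hyperbolic mapping torus of an irreducible injective endomorphism acts freely and
cocompactly on a CAT(0) cube complex, by Hagen--Wise \cite{HW}. So $H$ is virtually special
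\cite{Agol_Haken}, and hence virtually RFRS \cite{Agol_RFRS}. Its first $L^2$-Betti number
vanishes, as for every mapping torus of a finite complex \cite{Lueck}. By Kielak's theorem
\cite{Kielak}, a finite index subgroup of $H$ therefore maps onto $\Z$ with finitely generated
kernel $F'$.

The group $F'$ is finitely presented, because $H$ is coherent \cite{FH}. A finitely presented
normal subgroup of infinite index in a finitely generated group of cohomological dimension 2 is
free \cite{Bieri}. So $H$ is virtually $F'\rtimes\Z$, with $F'$ free and nontrivial. The case of
automorphisms now gives a surface subgroup that is quasiconvex in $H$, and so in $F*_\phi$.
\end{proof}

\subsection{Random endomorphisms}

\begin{corollary}\label{cor:random}
Fix $F$ of rank $k\ge2$, and let $\phi$ send the generators to independent, uniformly random
reduced words of length $n$. The probability that $F*_\phi$ has no surface subgroup is
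$\exp(-\Theta(n))$.
\end{corollary}
\begin{proof}
Let $a$ be a generator. With probability $(2k(2k-1)^{n-1})^{-k}$, every generator is sent to $a^n$.
The group is then $BS(1,n)$, which is solvable. This gives the lower bound.

For the upper bound, use the standard small cancellation estimate. Outside an event of
exponentially small probability, no word of length $\lfloor n/10\rfloor$ occurs in two different
positions among the images of the generators and their inverses. The Stallings graph of $\phi(F)$
is then a tree of radius less than $n/10$ together with $k$ arcs of length at least $4n/5$. The
label of each arc can be read in only one place in this graph. So $\phi$ is injective, it
multiplies cyclic lengths by at least $4n/5$, and $\phi(F)$ is malnormal.

By malnormality, $\phi(g)$ is a proper power only if $g$ is. Suppose $\phi^i(g)$ is conjugate to
$g^j$ for some $g\ne1$ and $i,j\ge1$. Taking roots, we may assume $g$ is not a proper power. Then
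$j=1$, which contradicts the growth of cyclic length. The absence of such a $g$ implies that
$F*_\phi$ is hyperbolic \cite{Mutanguha}, so Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
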